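\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bX}{\mathbf X}
\newcommand{\bF}{\mathbf F}
\newcommand{\bT}{\mathbf T}
\newcommand{\id}{\mathrm{id}}

\title{Torus actions and automorphism groups near minimal sets\\ of integrable dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every compact minimal set of a real analytic integrable system, Hamiltonian or not, is a torus, and is an orbit of a system-preserving analytic torus action defined around it. For compact orbits, this removes the finite type condition from a theorem of Nguyen Tien Zung. The first integrals and the auxiliary commuting fields may be meromorphic. We also prove that the local automorphism group is virtually Abelian, and that every recurrent trajectory of a complete integrable flow is quasi-periodic.
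\end{abstract}

\section{Introduction}

Let $M$ be a connected real analytic manifold of dimension $m=p+q$, with $p\ge1$ and $q\ge0$. Consider meromorphic vector fields $\bX=(X_1,\dots,X_p)$ and meromorphic functions $\bF=(F_1,\dots,F_q)$ on $M$ such that
\[
[X_i,X_j]=0,\qquad X_i(F_j)=0,\qquad X_1\wedge\dots\wedge X_p\not\equiv0,\qquad dF_1\wedge\dots\wedge dF_q\not\equiv0 ,
\]
see \cite{Bog}. Here meromorphic means locally the quotient of an analytic object by a nonzero analytic function. We add a finite, possibly empty, list $\bT$ of meromorphic tensor fields, for instance a Poisson structure, and call $\cS=(\bX,\bF,\bT)$ an \emph{integrable system}. A \emph{symmetry} is an analytic vector field, and an \emph{automorphism} is an analytic local diffeomorphism, which preserves every member of $\cS$.

The dynamics is given by symmetries $Y_1,\dots,Y_k$ defined on $M$. In the classical case $\bX$ and $\bF$ are analytic and $Y_i=X_i$. One may also take a single analytic field $Y_1=X_1$ and leave the other data meromorphic. A \emph{compact minimal set} is a nonempty compact set which is invariant under the flows of the $Y_i$ and has no smaller subset of this kind. Every compact orbit is one, and every nonempty compact invariant set contains one.

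The Liouville--Mineur--Arnold theorem provides a torus action around each regular compact orbit. For singular compact orbits, such actions were found in the nondegenerate case by Ito \cite{Ito} and Zung \cite{Z96}, and in corank one by Zung \cite{Z00}. In \cite{Z03}, Zung obtained them for orbits of \emph{finite type} of analytic systems. This means that the complexified fibre of $\bF$ through the orbit consists of finitely many complex orbits and contains a regular point. Kudryavtseva \cite{Kud} later gave criteria in terms of closed trajectories through regular points of that fibre. To our knowledge, all previous results for general degenerate orbits need hypotheses of this sort. We show that none is needed, and that the invariant set need not be assumed to be an orbit or a manifold.

\begin{theorem}\label{thm:action}
Let $K$ be a compact minimal set of symmetries $Y_1,\dots,Y_k$ of an integrable system $\cS$.

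{\rm(a)} $K$ is an analytic submanifold, and a torus of some dimension $r$. On a neighbourhood of $K$ there is a locally free analytic action of $\T^r$ which preserves $\cS$ and the $Y_i$ and has $K$ as an orbit. In particular the flows on $K$ are linear. If $\bT$ contains an analytic symplectic form for which $K$ is isotropic, the action is Hamiltonian.

{\rm(b)} Suppose that $\bX$ and $\bF$ are analytic, and that the connected component $N\supset K$ of a fibre $\bF^{-1}(\mathbf c)$ is compact. Suppose that $K$ meets the closure of the set of points of the complexified fibre at which this fibre has dimension $p$ and $X_1\wedge\dots\wedge X_p\ne0$. Then the action extends to a neighbourhood of $N$.
\end{theorem}

Isotropy is automatic for Liouville integrable systems, by Lemma \ref{lem:comm}. A complex fibre with finitely many orbits has pure dimension $p$, and its orbits of smaller dimension are nowhere dense in it. So the hypothesis of (b) holds for finite type orbits, and Theorem \ref{thm:action} contains the torus action theorem of \cite{Z03}. Part (b) does need a hypothesis. Let $h$ be a nonconstant analytic function on a closed symplectic surface $S$ of genus two, and take $X_1=X_h$ and $\bF=(y,yh)$ on $S\times\R$. Then $N=S\times\{0\}$ contains periodic orbits but has no nontrivial circle action.

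The second theorem of \cite{Z03} extends in the same way.

\begin{theorem}\label{thm:aut}
Let $K$ be as in Theorem \ref{thm:action}, and let $G_K$ be the group of germs along $K$ of automorphisms of $\cS$ which map $K$ onto itself. The time-one maps of the symmetries defined near $K$ and tangent to $K$ form an Abelian normal subgroup $G_K^0$ of finite index in $G_K$.
\end{theorem}

For complete flows, minimality can be weakened to recurrence.

\begin{theorem}\label{thm:rec}
Let $Y$ be a symmetry of $\cS$ with complete flow $g^t$. If $g^{t_j}(x)\to x$ for some sequence $|t_j|\to\infty$, then the closure of the trajectory of $x$ is a compact minimal set, hence a quasi-periodic torus as in Theorem \ref{thm:action}. Consequently $g^t$ has zero topological entropy on every compact invariant set.
\end{theorem}

The vanishing of entropy was recently proved by Chen and Jiang \cite{CJ} for analytically integrable geodesic flows, and by Liu, Liu and Zhang \cite{LLZ} for analytic Liouville integrable flows on compact regular energy levels. Theorem \ref{thm:rec} recovers this, extends it to non-Hamiltonian and meromorphic systems, and determines all the recurrent motions. Theorems \ref{thm:action} and \ref{thm:rec} fail for $C^\infty$ integrals, since the example of Bolsinov and Taimanov \cite{BT} contains the suspension of a hyperbolic toral automorphism. Completeness is needed too, as minimal directions on a translation surface of genus two with its cone points removed show.

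We also obtain a convergent normal form, with no Diophantine condition. This was known at fixed points \cite{Z02,Z05,Z18} and along finite type orbits \cite{Z03}.

\begin{corollary}\label{cor:nf}
A finite covering of a neighbourhood of $K$ has analytic coordinates $(\theta,y)\in\T^r\times(\R^{m-r},0)$, with $\{y=0\}$ lying over $K$, in which $\cS$ and the $Y_i$ do not depend on $\theta$ and
\[
Y_i=(\nu_i+O(|y|))\cdot\partial_\theta+(A_iy+O(|y|^2))\cdot\partial_y .
\]
Moreover, if $A_i^s$ is the semisimple part of the matrix $A_i$, then $(A_i^sy)\cdot\partial_y$ preserves $\cS$ and all the $Y_j$.
\end{corollary}

The affine cycles used in \cite{Z03} lie on the singular fibre, where they need not exist in our setting. We replace them by paths of formal isomorphisms (Section 2). A path with convergent ends yields a convergent symmetry (Section 3). It follows that the points with a given singularity type form a flat manifold, on which the dynamics is isometric. The theorems are deduced in Section 4.

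Several ideas are borrowed. Correcting approximate trajectories into fibres of $\bF$ is the method of \cite{Z02,Z05}. The set of points with a given singularity type is the analogue of the isosingular loci of Ephraim \cite{Eph} and Hauser--M\"uller \cite{HM}, and a related ``minimal carrier'' is used in \cite{LLZ}. For algebraic groups of jets in local dynamics, see \cite{Rib}, and \cite{MRS} for their virtual commutativity in integrable systems.

\section{Symmetries and formal isomorphisms}

Write $\fs_x$ for the space of germs of real symmetries at $x\in M$, and $\fg_x$ for the subspace of those vanishing at $x$. Write $G_x$ for the group of germs of real automorphisms fixing $x$. We begin with the formal version of \cite[Lemme 2.1]{Z03}.

\begin{lemma}\label{lem:comm}
A formal vector field $Z$ which preserves $\cS$ can be written $Z=\sum a_iX_i$, where the $a_i$ are quotients of formal series and $X_j(a_i)=0$. Any two such fields commute.
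\end{lemma}

\begin{proof}
Over the field of fractions, the $X_i$ form a basis of $\ker d\bF$, so $Z=\sum a_iX_i$. Then $0=[X_j,Z]=\sum X_j(a_i)X_i$. A second such field $Z'$ annihilates the $a_i$ and commutes with the $X_i$, so it commutes with $Z$.
\end{proof}

Fix a real chart around $x$ and a small complex ball $U\subset\C^m$ containing $x$. Write the members of $\cS$ on $U$ as $P_\nu/Q$. We may take $Q$ and the components of the $P_\nu$ holomorphic, real at real points, and without a common factor at any point of $U$. Put $\rho=(Q,P_1,P_2,\dots)$.

A \emph{formal isomorphism} from $x$ to $z\in U$ is an invertible complex formal map $\psi:(\C^m,x)\to(\C^m,z)$ with $\psi^*\cS=\cS$. Having no common factor is preserved by completion. By unique factorization, the condition on $\psi$ therefore means that $e\,\psi^*\rho=\rho$ for a unique formal unit $e$. Put
\[
\ell(\psi)=(D\psi(x),e(x))\in\cD_0:=GL_m(\C)\times\C^*.
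\]
Let $\Omega$ be the set of targets $z$ of formal isomorphisms from $x$. For $z\in\Omega$, let $L(z)$ be the set of the corresponding values $\ell(\psi)$. A family of formal series is called smooth if each coefficient is $C^\infty$ in the parameter.

\begin{lemma}\label{lem:lift}
{\rm(a)} $L=L(x)$ is an algebraic group defined over $\R$, and each $L(z)$ is a coset $aL$. There are closed analytic subsets $A_k,B_k$ of $U$ such that $\Omega=\bigcap_{k\ge0}(A_k\setminus B_k)$.

{\rm(b)} Near each point of $\Omega$ there is a holomorphic map $\sigma$ into $\cD_0$ with $\sigma(z)\in L(z)$ for $z\in\Omega$.

{\rm(c)} Let $c:[0,1]\to\Omega$ and $\lambda(t)\in L(c(t))$ be smooth paths. Let $\psi_0,\psi_1$ be formal isomorphisms from $x$ to $c(0),c(1)$ with $\ell(\psi_j)=\lambda(j)$. Then they are joined by a smooth family of formal isomorphisms $\psi_t$ from $x$ to $c(t)$ with $\ell(\psi_t)=\lambda(t)$.
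\end{lemma}

\begin{proof}
Translate sources and targets to the origin. The pairs $(\psi,e)$, consisting of any formal diffeomorphism and any unit, form a group acting on the right on tuples of tensors by $\rho\mapsto e\,\psi^*\rho$. The $(k+1)$-jets of $\psi$ together with the $k$-jets of $e$ form an algebraic group $\cD_k$, which acts algebraically on $k$-jets of tuples. The kernel of $\cD_{k+1}\to\cD_k$ is a vector group.

The $k$-jet $\rho_k(z)$ of $\rho$ at $z$ is holomorphic in $z$. The set
\[
I_k(z)=\{a\in\cD_k:\ \rho_k(z)\,a=\rho_k(x)\}
\]
is empty or a coset of the algebraic group $I_k(x)$. The orbit of $\rho_k(x)$ is smooth and open in its Zariski closure, and the orbit map is a submersion onto it. So $\{z:I_k(z)\neq\emptyset\}$ has the form $A_k\setminus B_k$. Near each point of this set there is a holomorphic map $\sigma_k$ into $\cD_k$ with $\sigma_k(z)\in I_k(z)$ whenever $I_k(z)\ne\emptyset$.

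The images of the $I_l(x)$ in $\cD_k$, $l\ge k$, form a decreasing sequence of algebraic groups. Hence they equal a fixed group $L_k$ for large $l$. For these $l$, and for $z$ in all the sets $A_j\setminus B_j$, the images of the $I_l(z)$ are nested cosets of $L_k$, so they equal one coset $L_k(z)$. The maps $L_{k+1}(z)\to L_k(z)$ are onto, and their inverse limit is the set of formal isomorphisms from $x$ to $z$. Thus $L(z)=L_0(z)$. This proves (a) and (b), since $L$ is stable under complex conjugation.

Along $c$, the sections $\sigma_l$ make $L_{k+1}(c(t))\to L_k(c(t))$ a smooth principal bundle. Its group is an algebraic subgroup of a vector group, so it is connected. A smooth section at level $k$ therefore lifts to level $k+1$ with prescribed end values. Induction on $k$ gives (c).
\end{proof}

\section{The existence of analytic symmetries}

Complete $\bX$ to a meromorphic frame on $U$ by fields $V_1,\dots,V_q$ with $V_l(F_j)=\delta_{jl}$. The dual coframe has the form $(\omega^1,\dots,\omega^p,dF_1,\dots,dF_q)$. Since the $X_i$ commute,
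\begin{equation}\label{eq:closed}
d\omega^i=\sum_j dF_j\wedge\vartheta^{ij}
\end{equation}
for some meromorphic $1$-forms $\vartheta^{ij}$. Fix a holomorphic function $\Delta\not\equiv0$ on $U$ which is a common denominator of all the $F_j,X_i,V_j,\omega^i,\vartheta^{ij}$. All our symmetries come from the next lemma.

\begin{lemma}\label{lem:key}
Let $\psi_t$, $0\le t\le1$, be a smooth family of formal isomorphisms from $x$ to points $c(t)\in U$. Suppose that $\psi_0$ and $\psi_1$ converge, and that the order of vanishing $d$ of $\Delta$ at $c(t)$ does not depend on $t$. Then the formal fields $\xi_t=(D\psi_t)^{-1}\partial_t\psi_t$ at $x$ preserve $\cS$, and
\[
Z=\int_0^1\xi_t\,dt
\]
converges.
\end{lemma}

\begin{proof}
The first claim follows by differentiating $\psi_t^*\cS=\cS$ in $t$. Thus $Z$ preserves $\cS$, and $Z=\sum\omega^i(Z)X_i$. Replacing $\psi_t$ by $\psi_t\circ\psi_0^{-1}$ and $x$ by $c(0)$, we may assume $\psi_0=\id$. We show that $Z$ converges on almost every complex line through $x$.

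\emph{Choice of a line.} Let $h_t(v)$ be the homogeneous part of degree $d$ of $\Delta\circ\psi_t$. It is a nonzero polynomial for each $t$. Every zero of $(t,v)\mapsto h_t(v)$ is a zero of some derivative $\partial_v^\alpha h$ whose $v$-gradient does not vanish there. So the zero set lies in countably many submanifolds of real dimension $2m-1$, and its projection to $\C^m$ is closed and has measure zero. Fix $v$ outside this projection and put
\[
\gamma(t,s)=\psi_t(x+sv).
\]
Let $\cA$ be the ring of smooth complex functions of $(t,u)\in[0,1]^2$. If $\eta\in\cA[[s]]^m$ and $\eta\equiv\gamma \pmod{s^2}$, then $\Delta(\eta)$ is $s^d$ times a unit. Any quotient of a holomorphic function by $\Delta^l$ can then be evaluated at $\eta$, with value in $s^{-ld}\cA[[s]]$.

As $\psi_t$ preserves $\bF$ and $\bX$, and $\xi_t=\sum\omega^i(\xi_t)X_i$, we have $\bF(\gamma)=\bF(x+sv)$ and $\omega^i(\partial_t\gamma)=\omega^i(\xi_t)(x+sv)$. Therefore
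\begin{equation}\label{eq:period}
\omega^i(Z)(x+sv)=\int_0^1\omega^i(\partial_t\gamma)\,dt .
\end{equation}

\emph{Deformation to a convergent path.} Put $\kappa=5d+2$ and $n=7d+3$. Let $\gamma'$ be the sum of the terms of $\gamma$ of degree less than $n$ in $s$, and put
\[
\beta(t,s)=\gamma'(t,s)+t\bigl(\gamma(1,s)-\gamma'(1,s)\bigr),\qquad \eta=(1-u)\gamma+u\beta .
\]
Since $\psi_1$ converges, $\beta$ is smooth in $t$ and holomorphic in $s$ on a fixed disc. Also $\eta\equiv\gamma\pmod{s^n}$, and $\eta=\gamma$ on the three sides $u=0$, $t=0$, $t=1$ of the square. We look for $w\in\cA[[s]]^q$ such that
\[
\delta=\eta+s^\kappa\sum_jw_jV_j(\eta)\qquad\text{satisfies}\qquad\bF(\delta)=\bF(x+sv).
\]
The difference $\bF(\eta)-\bF(x+sv)=\bF(\eta)-\bF(\gamma)$ has order at least $n-2d=\kappa+1$ in $s$. In the Taylor expansion of $\bF(\delta)$ at $\eta$, the linear term is $s^\kappa w$. The term of degree $l\ge2$ in $w$ has order at least $l(\kappa-d)-(l+1)d$, which exceeds $\kappa$ and tends to infinity with $l$. After division by $s^\kappa$, the equation becomes
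\[
w=sR(w),\qquad R\in\cA[w][[s]]^q .
\]
It has a unique solution, and so does its restriction to each side of the square. On the sides $u=0$, $t=0$, $t=1$ the solution is $w=0$. On the side $u=1$, $R$ is smooth in $t$ and holomorphic in $(s,w)$ near $0$. By the implicit function theorem, $\delta|_{u=1}$ is smooth in $t$ and holomorphic in $s$ on a fixed disc.

Now $\bF(\delta)$ does not depend on $(t,u)$. By \eqref{eq:closed}, $\omega^i(\partial_t\delta)\,dt+\omega^i(\partial_u\delta)\,du$ is a closed form on the square, coefficient by coefficient in $s$. It vanishes along the sides $t=0$ and $t=1$, where $\delta$ does not depend on $u$. By Stokes' formula, the right side of \eqref{eq:period} equals $\int_0^1\omega^i(\partial_t\delta)|_{u=1}\,dt$. This is a convergent Laurent series in $s$. Hence $Z(x+sv)$ converges.

\emph{Conclusion.} We finish with the classical Baire category argument. Let $Z_j$ be the homogeneous parts of $Z$ at $x$. The closed sets $\{v:|Z_j(v)|\le C^j\text{ for all }j\ge1\}$, $C\in\mathbb N$, cover a nonempty open set. So one of them contains a closed ball, with centre $v_0$ and radius $\varepsilon$. Since $Z_j(v)$ is the coefficient of $\tau^j$ in $Z_j(v_0+\tau v)$, Cauchy's inequality gives $|Z_j(v)|\le C^j$ for $|v|\le\varepsilon$. Thus $Z$ converges.
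\end{proof}

We first apply the lemma with a constant path $c$.

\begin{lemma}\label{lem:iso}
Let $\Gamma\subset G_x$ be any subset, $G_x^\Gamma$ its centralizer, and $\fg_x^\Gamma$ the space of $\Gamma$-invariant elements of $\fg_x$. Then $\exp\fg_x^\Gamma$ is a subgroup of finite index in $G_x^\Gamma$. In particular $G_x$ acts on $\fs_x$ through a finite group.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:comm}, $\exp\fg_x^\Gamma$ is a group and acts trivially on $\fs_x$. So the last claim follows from the case $\Gamma=\emptyset$.

The centralizer $C$ of $\ell(\Gamma)$ in $L(\R)$ is a real algebraic group, and has finitely many connected components. It suffices to show that each $\phi\in G_x^\Gamma$ with $\ell(\phi)$ in the identity component of $C$ lies in $\exp\fg_x^\Gamma$. Join $1$ to $\ell(\phi)$ by a smooth path in $C$. Lift it by Lemma \ref{lem:lift}(c) to a family $\psi_t$ from $\id$ to $\phi$, with $c(t)=x$. Lemma \ref{lem:key} gives a holomorphic field $Z$ which preserves $\cS$ and vanishes at $x$. On each space of jets of functions we have $\partial_t\psi_t^*=\xi_t\psi_t^*$, and the $\xi_t$ commute. Hence $\phi=\exp Z$.

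The linear part of $Z$ is real and $\Gamma$-invariant, because the path lies in $C$. Let $Z'$ be the complex conjugate of $Z$, or its image under an element of $\Gamma$. Then $Z-Z'$ has zero linear part and $\exp(Z-Z')=\id$. Looking at the term of lowest order, we get $Z=Z'$.
\end{proof}

Let $E$ be the set of images of $x$ under germs of real automorphisms of $\cS$. It is invariant under the flow of every symmetry.

\begin{lemma}\label{lem:E}
$E$ is an embedded analytic submanifold of $M$, and $T_yE=\{Z(y):Z\in\fs_y\}$ for $y\in E$. It carries a flat Riemannian metric invariant under all automorphisms. In local flat coordinates, the restrictions of symmetries to $E$ are exactly the constant vector fields.
\end{lemma}

\begin{proof}
\emph{The complex hull.} For $y\in E$, let $W_y$ be the smallest complex analytic germ at $y$ containing the germ of $E$. Automorphisms preserve $E$, so the $W_y$ are all isomorphic, of some dimension $n$. Take an $n$-dimensional representative $W$ of $W_x$ which contains $E$ near $x$. By minimality, $E$ contains a nonsingular point $y$ of $W$. The inclusion $W_y\subset(W,y)$ is then an equality, for reasons of dimension. So all the $W_y$ are smooth. After shrinking, $W$ is a connected manifold with $W_y=(W,y)$ for all $y\in E\cap W$. In particular, no proper analytic subset of $W$ contains $E\cap W$.

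It is enough to study $E$ near any one of its points. The order of vanishing of $\Delta$ is constant on $W$ outside a proper analytic subset, and we move $x$ to a point of $E$ outside that subset. We then shrink $W$ around $x$ so that this order is constant, $W$ is identified with a ball of $\C^n$, and the map $\sigma$ of Lemma \ref{lem:lift}(b) is defined on $W$. Since $E\cap W\subset\Omega$, we have $W\subset A_k$ for all $k$. Thus $W\cap\Omega=W\setminus\bigcup_kB_k$.

\emph{Construction of symmetries.} For each $y\in E\cap W$ choose an automorphism $g_y$ taking $x$ to $y$, and write $\ell(g_y)=\sigma(y)b_y$ with $b_y\in L$. Sort the points $y$ according to the connected component of $L$ containing $b_y$. There are finitely many classes, so on one class $E'$ no nonzero holomorphic function on $W$ vanishes identically. Fix $y_0\in E'$ and replace $\sigma$ by $\sigma b_{y_0}$. Then $b_{y_0}=1$, and $b_y$ lies in the identity component of $L$ for all $y\in E'$.

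Let $\sigma'$ be the $GL_m$-component of $\sigma$, and let $z$ be the inclusion of $W$ in $\C^m$. Define a holomorphic map $f:W\to\C^m$ by integrating along segments of the ball:
\[
f(y)=\int_{[y_0,y]}\sigma'(z)^{-1}dz .
\]
Its differential at $y_0$ is injective.

Let $y\in E'\setminus\{y_0\}$. The complex line through $y_0$ and $y$ cuts the ball $W$ in a disc. Each $B_k$ misses $y_0$ and $y$, so it meets this disc in a discrete set. Hence a smooth path $c$ in the disc joins $y_0$ to $y$ inside $\Omega$. Follow $\sigma$ along $c$, then stay over $y$ and go from $\sigma(y)$ to $\sigma(y)b_y$ in $L(y)$, using a smooth parametrization of the whole path. Lemmas \ref{lem:lift}(c) and \ref{lem:key}, with ends $g_{y_0}$ and $g_y$, give $Z\in\fs_x\otimes\C$ with
\[
Z(x)=\int_c\sigma'(z)^{-1}dz=f(y).
\]
The last equality is Cauchy's theorem in the disc.

Put $V=\{Z(x):Z\in\fs_x\}$. We have shown that $f(E')\subset V\otimes\C$. By the choice of $E'$, it follows that $f(W)\subset V\otimes\C$, so $\dim V\ge n$. On the other hand, take symmetries whose values at $x$ form a basis of $V$. Their flows sweep out from $x$ an analytic submanifold $P\subset E$ tangent to $V$. The complexification of $P$ lies in $W$, so it equals $W$ near $x$. Hence $E=P$ near $x$.

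\emph{The metric.} The commuting flows just used give coordinates on $E$ in which they are translations. Every symmetry is tangent to $E$ and commutes with these flows, so it restricts to a constant field. By Lemma \ref{lem:iso}, $G_x$ acts on $T_xE$ through a finite group. Choose an invariant inner product on $T_xE$ and transport it by automorphisms. The resulting metric is well defined, and is constant in the above coordinates.
\end{proof}

\section{Proof of Theorems \ref{thm:action}, \ref{thm:aut} and \ref{thm:rec}}

We use the classical fact that the isometry group of a connected Riemannian manifold, complete or not, is a Lie group acting properly (see \cite[Chapter II]{Kob}).

\begin{proof}[Proof of Theorem \ref{thm:action}(a)]
\emph{Step 1: $K$ is a torus.} Take $x\in K$, and let $E$ be as in Lemma \ref{lem:E}. The set $K\cap E$ contains the orbit of $x$, so it is dense in $K$. It is also locally closed, so it is open in $K$. Then $K\setminus E$ is compact and invariant, hence empty.

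The $Y_i$ are commuting Killing fields on $E$ which preserve $K$. A small $\varepsilon$-neighbourhood of $K$ in $E$ is therefore connected, relatively compact and invariant, and their flows on it are complete. Let $H$ be the closure, in its isometry group, of the group generated by these flows. It is a connected Abelian Lie group. By properness $K=Hx$ and $H$ is compact, so $K$ is a torus.

Take flat coordinates near a point $y\in K$. An automorphism which moves $y$ only slightly becomes an element of $G_y$ after composition with the flow of a symmetry. So its restriction to $E$ is affine, with linear part in a fixed finite group. The same holds, by passing to the limit, for the elements of $H$ near the identity. Hence one-parameter subgroups of $H$ act near $y$ by translations. It follows that $K$ is an analytic submanifold, with a global frame $\zeta_1,\dots,\zeta_r$ of fields which are locally restrictions of symmetries.

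\emph{Step 2: the $\zeta_a$ extend to symmetries near $K$.} Near $y\in K$, choose symmetries restricting to the $\zeta_a$. All symmetries are invariant under their flows. These flows therefore continue every germ in $\fs_y$ over a neighbourhood of $y$ in $K$ which does not depend on the germ. So the spaces $\fs_y$ form a locally constant sheaf on $K$. Its monodromy along a loop at $x$ is induced by a composition of such flows, which is an element of $G_x$. By Lemma \ref{lem:iso}, the monodromy group is finite.

Choose a germ in $\fs_x$ restricting to $\zeta_a$ and average it over the monodromy group. Since $\zeta_a$ is single-valued, we obtain a symmetry $Y'_a$, defined near $K$, with $Y'_a|_K=\zeta_a$.

\emph{Step 3: periodicity.} For $\tau\in\R^r$, let $g^\tau$ be the time-one map of $\tau\cdot Y'=\sum\tau_aY'_a$, a germ along $K$. The $\tau$ with $g^\tau(x)=x$ form a lattice, with a basis $\tau^1,\dots,\tau^r$. The germs at $x$ of the corresponding maps form an Abelian subgroup $\Gamma\subset G_x$, which induces the monodromy of Step 2. So every element of $\fg_x^\Gamma$ extends to a symmetry near $K$. This extension vanishes on $K$, since it commutes with the $Y'_a$.

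As $\Gamma\subset G_x^\Gamma$, Lemma \ref{lem:iso} gives an integer $n\ge1$ and fields $R_a\in\fg_x^\Gamma$ with $g^{n\tau^a}=\exp R_a$ near $x$. Put
\[
Z_a=n\tau^a\cdot Y'-R_a,\qquad a=1,\dots,r .
\]
These symmetries commute with each other and with the $Y_i$, and they frame $K$. Their time-one maps are the identity near $x$, hence near $K$ by analytic continuation. On the saturation of a small neighbourhood of $K$, they generate the required locally free action of $\T^r$.

In the symplectic case, the contraction of the symplectic form with $Z_a$ is a closed $1$-form whose pull-back to $K$ is zero. It is therefore exact on a tubular neighbourhood of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:action}(b)]
Let $Z$ be one of the $Z_a$, and write $Z=\sum a_iX_i$ on a complex neighbourhood of $K$. The $a_i$ are meromorphic first integrals. Choose a point $z_0$ as in the hypothesis, joined to $K$ by a path in the complex fibre within this neighbourhood. The $a_i$ are holomorphic at $z_0$; put $b_i=a_i(z_0)$.

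On a transversal to the orbit at $z_0$, the map $\bF$ is finite. So there are relations $\chi_i(\bF,a_i)=0$, where $\chi_i(\cdot,\tau_i)$ is a monic polynomial in $\tau_i$, with coefficients holomorphic near $\mathbf c$, and $\chi_i(\mathbf c,\tau_i)$ is a power of $\tau_i-b_i$. These relations persist along the path and along $K$. Hence $a=(a_i)$ is holomorphic near $K$ and equals $b=(b_i)$ on $K$. In particular $b$ is real.

Let $\Phi_\tau$ be the time-one map of $\sum\tau_iX_i$. Since $N$ is compact and invariant, $\Phi_\tau(z)$ is holomorphic on $U_1\times B$, where $B$ is a small complex ball around $b$ and $U_1$ is a connected complex neighbourhood of $N$. If $U_1$ is small enough, the set
\[
\Sigma=\{(z,\tau)\in U_1\times B:\ \chi_i(\bF(z),\tau_i)=0\text{ for all }i\}
\]
is finite and proper over $U_1$. Its irreducible component $\Sigma_0$ containing the graph of $a$ near $K$ has dimension $m$, so it maps onto $U_1$. The identity $\Phi_\tau(z)=z$ holds on that graph, hence on $\Sigma_0$.

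If $(z,\tau)$ and $(z,\tau')$ lie in $\Sigma_0$, then $\Phi_{\tau-\tau'}(z)=z$. In a chart, a vector field with Lipschitz constant less than $2\pi$ has no nonconstant trajectory of period one \cite{Yor}. For $B$ small, this gives $\sum(\tau_i-\tau_i')X_i(z)=0$, so $\tau=\tau'$ for generic $z$. Thus $\Sigma_0\to U_1$ has degree one. By Riemann's extension theorem, $a$ extends holomorphically to $U_1$, with $a=b$ on $N$.

So each $Z_a$ extends to a neighbourhood of $N$, and its flow preserves $N$. Reality, commutation, periodicity and the invariance of $\cS$ and of the $Y_i$ follow by analytic continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aut}]
By Lemma \ref{lem:comm}, $G_K^0$ is an Abelian group, and it is clearly normal. It is transitive on $K$. So it suffices to show that it contains a subgroup of finite index of the stabilizer of $x$ in $G_K$.

This stabilizer embeds in $G_x$. By Lemma \ref{lem:iso}, its elements which act trivially on $\fs_x$ form a subgroup of finite index. They preserve the $Y'_a$ near $K$, so they lie in $G_x^\Gamma$, with $\Gamma$ as in Step 3. By Lemma \ref{lem:iso} again, a further subgroup of finite index lies in $\exp\fg_x^\Gamma$. By Step 3 and analytic continuation, this subgroup lies in $G_K^0$.
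\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
The flow acts by isometries on the connected component of $E$ containing $x$. A one-parameter subgroup of a Lie group is either a proper map from $\R$ or has compact closure. Since $E$ is embedded, $g^{t_j}(x)\to x$ in $E$, and properness of the action excludes the first case. So the closure of the trajectory is an orbit of a compact Abelian group in which the flow is dense. It is a compact minimal set.

For an ergodic probability measure on a compact invariant set, almost every point is recurrent and has a trajectory dense in the support. The support is therefore a torus with a linear flow, and the measure has zero entropy. The variational principle completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nf}]
On $K$ we have $Y_i=\nu_i\cdot Z$ with $\nu_i\in\R^r$, so $Y_i-\nu_i\cdot Z\in\fg_x$. Consider the Zariski closure in $L$ of the group generated by the images under $\ell$ of the flows of these fields. It is connected, commutative and defined over $\R$. Its maximal compact torus $C$ is stable under complex conjugation. The complexified Lie algebra of $C$ contains the semisimple parts of the generators.

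Apply Lemmas \ref{lem:lift}(c) and \ref{lem:key} to a circle subgroup of $C$, with $c(t)=x$ and $\psi_0=\psi_1=\id$. As in Lemma \ref{lem:iso}, we obtain a unique holomorphic field preserving $\cS$, with time-one map $\id$ and with the corresponding linear part. So $C$ acts holomorphically near $x$. This action preserves $\cS$, the $Y_j$ and the $Z_a$, and by uniqueness it is compatible with conjugation.

Start from real coordinates centred at $x$ in which $Z_a=\partial/\partial\theta_a$. Bochner's average $\int_C Dh(x)^{-1}\circ h\,dh$ is real, commutes with translations in $\theta$, and linearizes $C$. Averaging a real projection gives a real $C$-invariant complement to $T_xK$. We thus obtain coordinates $(\theta,y)$ near $x$ in which $C$ acts linearly on $y$ and trivially on $\theta$. The semisimple part of the linearization of $Y_i-\nu_i\cdot Z$ is then block diagonal, so it equals $(A_i^sy)\cdot\partial_y$. This field therefore preserves $\cS$ and the $Y_j$.

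Finally, the torus action defines a map $(\theta,y)\mapsto\theta\cdot(0,y)$. It is a local diffeomorphism along $\T^r\times\{0\}$, where it restricts to a finite covering of $K$. So it is a finite covering between suitable neighbourhoods.
\end{proof}

\end{document}
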